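\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotic distributions for the power of two choices on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
There is a queue at each site of the $d$-dimensional torus of side $L$. Customers arrive at each site at unit rate, inspect a random neighbour, and join the shorter of the two queues. This is the greedy graphical allocation process.

With unrestricted choices, queue lengths are known to be asymptotically independent. With local choices they have been conjectured to fluctuate like a Gaussian free field. We prove that, in every dimension $d\ge2$, the rescaled queue lengths on the time scale $L^2$ converge to the solution of the additive stochastic heat equation, with a strictly positive diffusion constant. At slowly growing multiples of $L^2$ they converge to the Gaussian free field.
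\end{abstract}

\section{Introduction}

We study the power of two choices when the two queues on offer must be neighbours. Fix a dimension $d\ge2$, let $L\ge3$, and put a queue at each of the $n=L^d$ sites of the torus $(\Z/L\Z)^d$. Customers arrive at the sites in independent Poisson processes of rate 1. A customer arriving at $u$ inspects a uniformly random neighbour $v$. She moves to $v$ if the queue there is strictly shorter, and otherwise stays at $u$. The queues start empty and there are no departures.

Let $X_t(u)$ be the length of queue $u$ at time $t$, so that $\E X_t(u)=t$. In effect each customer picks a random edge and joins its less loaded end, with ties settled by a fair coin. This is the \emph{greedy graphical allocation process} of \cite{KP,PTW}, run in continuous time.

When choices are unrestricted, the asymptotic picture is one of independence. For the supermarket model, Graham~\cite{Gr} proved propagation of chaos. Luczak and McDiarmid~\cite{LM} showed that a fixed number of queue lengths are independent up to a total variation error of order $n^{-1}$, apart from logarithms, uniformly in time.

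Much less is known for local choices on graphs which do not expand. The bound of Peres, Talwar and Wieder~\cite{PTW} on the gap between the largest and smallest loads is $O(L\log L)$ on the torus. Bansal and Feldheim~\cite{BF} record the conjectures that greedy loads on the cycle converge to Brownian motion, and that on other graphs they fluctuate like the classical models of statistical mechanics. They report the suggestion of Peres that the gap is governed by the Gaussian free field. Okechukwu~\cite{Ok} recently proved a lower bound of order $\sqrt n$ for the gap on the cycle. Bounds of free field order are known for a linear variant in which the two loads are averaged~\cite{ANS,Kr}.

In physics, deposition rules of this kind are standard examples for the Edwards--Wilkinson universality class~\cite{EW,Fa}. Gaussian limits have been proved for reversible gradient interfaces~\cite{NS,GOS}, using an explicit Gibbs measure and uniform convexity. The greedy process is not reversible, no formula is known for its equilibrium, and a customer responds only to the sign of a difference. We know of no earlier scaling limit for it in dimension two or more. Our contribution is to establish one in all these dimensions.

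Throughout, $u\sim v$ means that $u$ and $v$ are neighbours, $|\cdot|$ is the maximum norm on $\Z^d$, and $\|Y\|_p=(\E|Y|^p)^{1/p}$. Constants $C$ may change from line to line. They depend only on $d$, except in Section~\ref{sec.main}, where they may also depend on the fixed times and test functions.

\subsection{Main results}

For a smooth function $\varphi$ on $\R^d/\Z^d$ and $\tau\ge0$, let
\[
Z^L_\tau(\varphi)=L^{-1-d/2}\sum_u\varphi(u/L)\,\bigl(X_{\tau L^2}(u)-\tau L^2\bigr).
\]
Write $(\cdot,\cdot)$ for the $L^2$ inner product on $\R^d/\Z^d$.

\begin{theorem}\label{thm.main}
For each $d\ge2$ there is a constant $\kappa\in(0,\infty)$ such that the following holds. Let $\tau_1,\dots,\tau_m\ge0$ and let $\varphi_1,\dots,\varphi_m$ be smooth. As $L\to\infty$, the vector $(Z^L_{\tau_i}(\varphi_i))_{i\le m}$ converges in distribution, together with its covariances, to the centred Gaussian vector with covariances
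\[
\int_0^{\tau_i\wedge\tau_j}\bigl(e^{(\tau_i-s)\kappa\Delta}\varphi_i,\ e^{(\tau_j-s)\kappa\Delta}\varphi_j\bigr)\,ds .
\]
\end{theorem}

The limit is the solution of the Edwards--Wilkinson equation
\[
\partial_\tau Z=\kappa\Delta Z+\dot W,\qquad Z_0=0,
\]
where $\dot W$ is space-time white noise. The positivity of $\kappa$ is an essential part of the statement, since random routing gives the same result with $\kappa=0$.

\begin{corollary}\label{cor.gff}
There is a sequence $\tau_L\to\infty$ such that the variables $Z^L_{\tau_L}(\varphi)$, for trigonometric polynomials $\varphi$ of mean zero, converge jointly in distribution to the Gaussian free field with covariance $(2\kappa)^{-1}(\varphi,(-\Delta)^{-1}\psi)$.
\end{corollary}

Thus local choice replaces chaos by long-range Gaussian correlations. The results also describe a critically loaded supermarket model on the torus, in which each server removes one customer at each integer time and all queues start with a common length at least $L^{3/2}$. By Lemma~\ref{lem.conc} below, with probability tending to 1 no queue empties by time $\tau L^2$, and then the queue lengths are $X_t-\lfloor t\rfloor$ plus a constant.

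We do not prove the corollary for the equilibrium distribution itself, and we obtain no new bound on the gap. Our method does not cover exponential service times.

\subsection{Outline of the proof}

As in \cite{LM}, we follow an extra customer. If we index the process by queue length instead of by time, her motion becomes a sequence of local averaging operations. In particular it is doubly stochastic, although the equilibrium is unknown (Section~\ref{sec.prelim}). We must show that she diffuses.

The difficulty is that she cannot cross an edge whose ends have very different loads, and such edges might form barriers. In Section~\ref{sec.apriori} we show that the variance at level $k$ grows more slowly than $k^{1/2}$. In Section~\ref{sec.local} we show that this is just enough to exclude barriers at all scales. Sections~\ref{sec.corr} and~\ref{sec.main} homogenise the motion and complete the proof.

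Several tools are borrowed. Perturbing event times is the idea behind perturbation analysis of queues~\cite{HC}. Comparing two copies through their squared distance is used in~\cite{FS}. A first moment bound on neighbouring differences, like Lemma~\ref{lem.mom}(a), is due to Olesker-Taylor, Sauerwald and Zanetti (see~\cite{Ok}). Disjoint crossings are used to bound conductivity in~\cite{GK}. Correctors and perturbed test functions go back to~\cite{BLP,KV}. Degenerate time-dependent environments are treated in~\cite{BR}, under moment conditions which are not available to us.

\section{Preliminaries}\label{sec.prelim}

\subsection{The extra customer}

Call an ordered pair $\sigma=(u,v)$ of neighbours a \emph{slot}. Each slot is used by customers at rate $1/(2d)$. It \emph{points to} $u$ if $X(u)\le X(v)$, and to $v$ otherwise. Let $\sigma_s$ be the site to which it points at time $s$, and let $\nu_s(u)$ be the number of slots pointing to $u$. Then $X(u)$ jumps at rate $\nu_s(u)/(2d)\le2$, and the processes
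\[
M_t(u)=X_t(u)-\frac1{2d}\int_0^t\nu_s(u)\,ds
\]
are orthogonal martingales.

Given the path of $X$, define a walker as follows. She waits at her site $u$ until $X(u)$ jumps. She then picks uniformly one of the slots which pointed to $u$ just before the jump, and goes to the site to which that slot now points. Fix $t$ and a function $\phi$ on the sites. Let $q_s(u)$ be the expected value of $\phi$ at her position at time $t$, given the path of $X$, if she is at $u$ at time $s$.

\begin{lemma}\label{lem.extra}
For each bounded deterministic function $G_s(u)$,
\[
\Bigl\|\sum_u\phi(u)(X_t(u)-t)-\sum_u\int_0^tG_s(u)\,dM_s(u)\Bigr\|_2^2
\le\frac1{2d}\,\E\int_0^t\sum_\sigma\bigl(q_s(\sigma_s)-G_s(\sigma_s)\bigr)^2ds .
\]
\end{lemma}

\begin{proof}
Let $F_s(h)=\E[\sum_u\phi(u)X_t(u)\mid X_s=h]$. Run processes from $h$ and from $h+\mathbf 1_u$, using the same slots at the same times. If the slot used does not point to $u$ in the smaller process, then it points to the same site in both. If it does point to $u$, then the smaller process jumps at $u$, and the extra customer passes to the site to which the slot now points. So the two processes always differ by one customer.

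Given the path of the smaller process, the slots responsible for its jumps are independent, and uniform among those eligible. Hence the extra customer moves as our walker does, and
\[
F_s(X_s+\mathbf 1_u)-F_s(X_s)=\E[q_s(u)\mid X_r,\ r\le s].
\]
The martingale $F_s(X_s)-F_0(X_0)$ is the stochastic integral of these differences against $M$. Now use the isometry for stochastic integrals and Jensen's inequality.
\end{proof}

\subsection{Levels and blocks}

We construct $X$ from independent exponential variables $W_{u,k}$ of mean $2d$. Queue $u$ passes from length $k$ to $k+1$ when the integral of $\nu_s(u)$, over the time spent at length $k$, reaches $W_{u,k}$. Let $T_u(k)$ be the time at which it reaches length $k$. This is finite, since a shortest queue always has positive rate.

Give the slot $\sigma=(u,v)$ the \emph{height} $\min\{2X(u),2X(v)+1\}$. The height is even exactly when $\sigma$ points to $u$. It first becomes at least $j$ at time $S(\sigma,j)$, where
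\[
S(\sigma,2k)=\max\{T_u(k),T_v(k)\},\qquad S(\sigma,2k+1)=\max\{T_u(k+1),T_v(k)\}.
\]
Call $c=(\sigma,j)$ a \emph{cell}, and write $c^\pm=(\sigma,j\pm1)$ and $f^\pm(c)=f(c^\pm)$. The \emph{duration} $\xi(c)=S(c)-S(c^-)$ is the time that $\sigma$ spends at height $j-1$. The cell is \emph{active} if $\xi(c)>0$.

\emph{Level} $k$ consists of the cells with $j\in\{2k+1,2k+2\}$. It is partitioned into the \emph{blocks}
\[
B(u,k)=\{((u,v),2k+1),\ ((v,u),2k+2):\ v\sim u\}.
\]
This block contains one cell from each of the $4d$ slots at $u$. Its duration is the time for which that slot points to $u$ while $X(u)=k$. So, for $B=B(u,k)$, with $T_B=T_u(k+1)$ and $W_B=W_{u,k}$, we have
\begin{equation}\label{eq.block}
S(c)=\max\{S(c^-),T_B\}\quad(c\in B),\qquad \sum_{c\in B}\xi(c)=W_B .
\end{equation}
We shall often use the fact that summing $f-f^-$ over the blocks of level $k$ gives $\sum_\sigma[f(\sigma,2k+2)-f(\sigma,2k)]$. A block is \emph{$\lambda$-full} if all its durations are at least $\lambda$.

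\begin{lemma}\label{lem.comp}
Suppose that $(S,T,W)$ and $(S',T',W')$ both satisfy \eqref{eq.block} on $B$. Put $\delta=S-S'$, $\delta_B=T_B-T'_B$ and $\zeta=\xi-\xi'$. Then $\delta_B$ lies between the least and greatest values of $\delta$ on $B$, and for $c\in B$
\begin{equation}\label{eq.sign}
\zeta(c)(\delta_B-\delta(c))=\xi'(c)(S(c)-T_B)+\xi(c)(S'(c)-T'_B)\ge0 .
\end{equation}
With $D_B=\sum_{c\in B}[\zeta(c)^2+2\zeta(c)(\delta_B-\delta(c))]$, we have
\begin{equation}\label{eq.energy}
\sum_{c\in B}\bigl(\delta(c)^2-\delta(c^-)^2\bigr)=-D_B+2\delta_B(W_B-W'_B).
\end{equation}
If $W_B=W'_B$, then $\sum_B\Psi(\delta)\le\sum_B\Psi(\delta^-)$ for every convex $\Psi$.
\end{lemma}

\begin{proof}
Each system has an active cell. We have $\delta\le\delta_B$ at a cell active in the first system, and $\delta\ge\delta_B$ at a cell active in the second. The identity in \eqref{eq.sign} holds because $\xi(S-T_B)=\xi'(S'-T'_B)=0$ on $B$. Since $\zeta=\delta-\delta^-$ and $\sum_B\zeta=W_B-W_B'$, we obtain \eqref{eq.energy}. Finally, by convexity and \eqref{eq.sign},
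\[
\Psi(\delta)-\Psi(\delta^-)\le\Psi'(\delta)\zeta\le\Psi'(\delta_B)\zeta ,
\]
and the right side sums to zero if $W_B=W_B'$.
\end{proof}

Let $y_k(\sigma)=S(\sigma,2k)-k$. By \eqref{eq.block} and symmetry, $\E y_k(\sigma)=0$. Let $\F_k$ be generated by the $W_{u,i}$ with $i<k$.

\begin{lemma}\label{lem.conc}
The function $y_k$ is $\F_k$-measurable. Let $\rho$ be a function on slots with $\sum\rho^2=1$. Given $\F_k$, the sum $\sum_\sigma\rho(\sigma)y_{k+r}(\sigma)$ differs from its conditional mean by more than $z\sqrt r$ with probability at most $Ce^{-z/C}$.
\end{lemma}

\begin{proof}
Compare the processes built from $W$ and $W'$. Let $\Delta_k$ be the Euclidean norm of $\delta(\cdot,2k)$, and let $b_k$ and $w_k$ be the Euclidean norms of $\zeta$ and $W-W'$ over level $k$. By Lemma~\ref{lem.comp},
\[
\Delta_{k+1}^2\le\Delta_k^2-b_k^2+C(\Delta_k+b_k)w_k ,
\]
and so $\Delta_{k+1}\le\Delta_k+Cw_k$. This gives measurability. It also shows that our sum is a $C\sqrt r$-Lipschitz function, in the Euclidean norm, of the variables at levels $k,\dots,k+r-1$. A 1-Lipschitz function of independent exponential variables of mean $2d$ deviates from its mean by more than $z$ with probability at most $Ce^{-z/C}$, whatever the number of variables~\cite{Le}.
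\end{proof}

The \emph{restart at level $k$} is the process which begins empty at time $k$ and is driven by the $W_{u,i}$ with $i\ge k$. We number its levels from $k$ and mark its quantities with primes. Thus $y'_{k+i}$ has the law of $y_i$ and is independent of $\F_k$. The last part of Lemma~\ref{lem.comp} gives $\|y_{k+i}-y'_{k+i}\|_p\le\|y_k\|_p$, and hence
\begin{equation}\label{eq.sub}
\|y_{k+i}\|_p\le\|y_k\|_p+\|y_i\|_p\qquad(p\ge1).
\end{equation}

\section{A first bound on the fluctuations}\label{sec.apriori}

Our aim here is the following bound. It is far from the expected truth, but any exponent below $1/2$ will suffice.

\begin{proposition}\label{prop.var}
There is a constant $\gamma\in(0,1)$ such that $\E y_k^2\le Ck^{(1-\gamma)/2}$ for all $k\le L^3$.
\end{proposition}

For a function $w$ on slots, let $\osc_uw$ be the difference between its greatest and least values on the slots at $u$. Put $g_k=\osc_uy_k$. For $\ell\le L$, let $w^{[\ell]}(\sigma)$ be the average of $w$ over the translates of $\sigma$ by $\{0,\dots,\ell-1\}^d$. If the law of $w$ is translation invariant, then summing along a path gives
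\begin{equation}\label{eq.path}
\E|w(\sigma)-w(\sigma+z)|\le C\ell\,\E\osc_uw\qquad(|z|\le\ell).
\end{equation}
Also, by Lemma~\ref{lem.conc} and since $d\ge2$,
\begin{equation}\label{eq.smooth}
\bigl\|y^{[\ell]}_{k+r}-\E[y^{[\ell]}_{k+r}\mid\F_k]\bigr\|_4\le C\sqrt r/\ell .
\end{equation}

\begin{lemma}\label{lem.mom}
There is a constant $\beta>0$ such that, for each $K\ge1$:
\begin{description}
\item{(a)} $\sum_{k\le K}\E g_k\le CK$;
\item{(b)} $\|y_K\|_4\le CK^{1/4}$ if $K\le L^4$;
\item{(c)} the expected number of $2$-full blocks $B(u,k)$ with $k<K$ is at least $\beta K$.
\end{description}
\end{lemma}

\begin{proof}
Let $p\in\{1,4\}$, $\Psi(z)=|z|^{p+1}$ and $\tilde S(\sigma,j)=S(\sigma,j)-j/2$. Fix $B=B(u,k)$ and put $a=\min_{c\in B}S(c^-)-k-1$. The minimum is the time at which $W_B$ starts to be used, so $a$ is independent of $W_B$.

We have $\tilde S\ge a$ on $B$, and $\tilde S\le a+W_B+1$ on its active cells. Also, every value of $y_{k+1}$ on a slot at $u$ is a value of $\tilde S$ on $B$. By convexity,
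\begin{align*}
\sum_B\bigl(\Psi(\tilde S)-\Psi(\tilde S^-)\bigr)&\le\sum_B\Psi'(\tilde S)(\xi-\tfrac12)\\
&\le W_B\Psi'(a+W_B+1)-2d\,\Psi'(a)-\tfrac12\osc_u\Psi'(y_{k+1}).
\end{align*}
Since $\E W_B=2d$, the first two terms together have mean at most $C(1+\E|a|^{p-1})$, which is at most $C(1+\E|y_k|^{p-1})$. Summing over the blocks of the first $K$ levels gives
\begin{equation}\label{eq.bv}
\sum_{k\le K}\E\osc_u\Psi'(y_k)\le C\sum_{k<K}\bigl(1+\E|y_k|^{p-1}\bigr).
\end{equation}
The case $p=1$ is (a).

Now take $p=4$, and let $N^4=K^{-1}\sum_{k\le K}\E y_k^4$. We have $|z-z'|^4\le C|\Psi'(z)-\Psi'(z')|$. So \eqref{eq.path}, \eqref{eq.smooth} and \eqref{eq.bv} give
\[
N^4\le C\ell(1+N^3)+CK^2/\ell^4 .
\]
With $\ell=\lceil K^{1/4}\rceil$ we obtain $N\le CK^{1/4}$. Averaging \eqref{eq.sub} over $k+i=K$ gives (b).

By (a) there is a constant $M$ such that $\pr(g_k\le M)$ is at least $1/2$ on average over $k<K$. Suppose that $g_k\le M$, that $W_{v,k}\le1$ for all $v\sim u$, and that $W_{u,k}\ge4d(M+3)$. Then the times $S(c^-)$ for $c\in B(u,k)$ differ by at most $M+1$, and some duration is at least $M+3$. Hence the block is $2$-full. The conditions on $W$ are independent of $\F_k$, and (c) follows.
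\end{proof}

Next we compare the process with its restarts. Let $D^k_B$ denote the quantity $D_B$ for the process and its restart at level $k$. The point of the next lemma is that its bounds do not depend on the age of the process.

\begin{lemma}\label{lem.restart}
Let $r,M,m$ lie between $1$ and $\min\{K,L^4\}$, with $r$ and $m$ integers. On average over $0\le k<K$:
\begin{description}
\item{(a)} $\sum_{i<r}\E D^k_{B(u,k+i)}\le Cr^{5/6}$;
\item{(b)} $\E(g_k-M)^+\le CM^{-1/6}$;
\item{(c)} with probability at least $1-Cm^{-1/12}$, one of the blocks $B(u,k),\dots,B(u,k+m-1)$ is $1$-full.
\end{description}
\end{lemma}

\begin{proof}
(a) Let $V(k)=\E y_k^2$ and $Y=y_{k+r}-\E[y_{k+r}\mid\F_k]$. Since $\E[y'_{k+r}\mid\F_k]=0$, Jensen's inequality gives
\[
\E(y_{k+r}-y'_{k+r})^2\ge V(k+r)-\E Y^2 .
\]
So by \eqref{eq.energy} the sum in (a) is at most $2d\,(V(k)-V(k+r)+\E Y^2)$. The average of $V(k)-V(k+r)$ is at most $K^{-1}\sum_{k<r}V(k)\le Cr^{1/2}$.

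By \eqref{eq.path} and \eqref{eq.smooth} with $\ell=\lceil r^{1/4}\rceil$, we have $\E|Y|\le Cr^{1/4}(1+\E g_{k+r})$. By \eqref{eq.smooth} with $\ell=1$, we have $\E Y^4\le Cr^2$. Hence
\[
\E Y^2\le(\E|Y|)^{2/3}(\E Y^4)^{1/3}\le Cr^{5/6}(1+\E g_{k+r}),
\]
and we finish using Lemma~\ref{lem.mom}(a).

(b) Let $R$ be the sum of the $W_{v,i}$ over $k\le i<k+r$ and over $v=u$ or $v\sim u$. In these levels each slot at $u$ advances by at most $R$. Let $e$ be an edge at $u$ whose slots maximise $y_k$. Each cell $c$ of these two slots in a block $B=B(u,k+i)$ with $i<r$ then satisfies $S(c)-T_B\ge g_k-R$.

Let $\Xi$ be the total duration of these cells in the restart. Then $\Xi\le R$, and $\E[\Xi\mid\F_k]=r$ by symmetry. By \eqref{eq.sign},
\[
\E\Bigl[\sum_{i<r}D^k_{B(u,k+i)}\Bigm|\F_k\Bigr]\ge2(rg_k-\E R^2)\ge2r(g_k-C_1r)
\]
for a constant $C_1\geq1$. The left side is also non-negative. So by (a), the average of $\E(g_k-C_1r)^+$ is at most $Cr^{-1/6}$. Take $r=\lfloor M/C_1\rfloor$, or use Lemma~\ref{lem.mom}(a) if $M<C_1$.

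(c) Let $p=\lceil m^{1/14}\rceil$ and $r=\lfloor m/p\rfloor$. Run the restarts at levels $k,k+r,\dots,k+(p-1)r$, each for $r$ levels. These runs are independent. By Lemma~\ref{lem.mom}(c), each has probability at least $\beta/2$ of containing at least $\beta r/2$ blocks at $u$ which are $2$-full. If one does, and the process has no $1$-full block there, then the corresponding sum of the $D_B$ is at least $\beta r/2$. By (a), with $2K$ in place of $K$, and Markov's inequality, the failure probability is on average at most
\[
(1-\beta/2)^p+Cp\,r^{-1/6}\le Cm^{-1/12}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.var}]
Let $K\le L^3$ be large, and put $r=\lceil K^{1/2}\rceil$, $m=\lceil r^{1/24}\rceil$ and $M=m^{1/14}$. Choose $k<K$ and $i<r$ uniformly and independently, and include this choice in all expectations. Let $w=y_{k+i}-y'_{k+i}$, where the restart is at level $k$.

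Consider the cells of the slots at $u$ in the $m$ levels starting at $k+i$. By Lemma~\ref{lem.restart}(a), each has $\E\zeta^2\le Cr^{-1/6}$. Suppose that one of the blocks at $u$ in these levels has all its cells active in both processes. Then $\delta$ is constant on that block. So $\osc_uw\le2\sum|\zeta|$, where the sum is over the cells just described.

Such a block exists if the process has a $1$-full block in these levels and $\sum\zeta^2<1$. By Lemma~\ref{lem.restart}(c), this fails with probability at most $C(m^{-1/12}+mr^{-1/6})$. When it fails, we use $\osc_uw\le g_{k+i}+g'_{k+i}$ and apply Lemma~\ref{lem.restart}(b) to both terms. Altogether
\[
\E\osc_uw\le Cmr^{-1/12}+CM(m^{-1/12}+mr^{-1/6})+CM^{-1/6}\le Cm^{-1/84}\le CK^{-2\alpha},
\]
where $\alpha=1/8064$.

Take $\ell=\lceil K^{1/4+\alpha}\rceil\le L$. By \eqref{eq.path}, \eqref{eq.smooth} and Lemma~\ref{lem.mom}(b),
\[
\E|y_{k+i}|\le\E|y'_{k+i}|+\E|w-w^{[\ell]}|+\E|w^{[\ell]}|
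\le C\bigl(r^{1/4}+\ell K^{-2\alpha}+\sqrt K/\ell\bigr)\le CK^{1/4-\alpha}.
\]
The level $k+i$ takes each value in $[r,K)$ with probability $1/K$, and the levels below $r$ are covered by Lemma~\ref{lem.mom}(b). So \eqref{eq.sub} gives $\E|y_K|\le CK^{1/4-\alpha}$. Finally,
\[
\E y_K^2\le(\E|y_K|)^{2/3}(\E y_K^4)^{1/3}\le CK^{1/2-2\alpha/3}.\qedhere
\]
\end{proof}

\section{The local limit}\label{sec.local}

\subsection{Construction}

Now take independent variables $W_{u,k}$ for all $u\in\Z^d$ and $k\in\Z$, and define cells and blocks for all these indices. The shifts of $(u,k)$ act on cells and on $W$. A \emph{stationary field} is a function of a cell and of $W$ which is invariant under this joint action. It is determined by its values on $B_0=B(0,0)$.

A \emph{copy} is the process obtained by wrapping a cube of $\Z^d$ into a torus, starting it empty at some time and level $b$, and driving it by the $W_{u,k}$ with $u$ in the cube and $k\ge b$.

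\begin{proposition}\label{prop.limit}
There is a stationary field $\xi^*\ge0$, with $\sum_B\xi^*=W_B$ for each block, whose construction commutes with reflections and permutations of the coordinates, and which has the following properties.
\begin{description}
\item{(a)} For each power of two $\ell$ there is a stationary field $\xi^{(\ell)}\ge0$ with $\E(\xi^*-\xi^{(\ell)})^2\le C\ell^{-1-\gamma}$. Its values on $B(u,k)$ depend only on the $W_{v,i}$ with $|v-u|\le5\ell$.
\item{(b)} For each $H\ge1$, the durations $\xi$ of a copy of side $L$, centred at $0$ and started at level $0$, satisfy
\[
\sum_{|u|\le L/4}\ \sum_{0\le k<HL^2}\ \sum_{c\in B(u,k)}\E(\xi(c)-\xi^*(c))^2\le C_HL^{d+1-\gamma}.
\]
\item{(c)} With positive probability $B_0$ is $1$-full for $\xi^*$.
\end{description}
\end{proposition}

\begin{proof}
Suppose that two copies both contain $z+[-3\ell,3\ell]^d$, and that both start at levels in $[b-H\ell^2,b]$. We claim that
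\begin{equation}\label{eq.cacc}
\sum_{|u-z|\le\ell}\ \sum_{b\le k<b+H\ell^2}\ \sum_{c\in B(u,k)}\E\zeta(c)^2\le C_H\ell^{d+1-\gamma}.
\end{equation}
We may assume that $\ell$ is large, since $\xi\le W_B$. Take a $C/\ell$-Lipschitz function $\eta$ on slots with values in $[0,1]$. Let it equal $1$ on the slots at sites within distance $\ell$ of $z$, and vanish beyond distance $2\ell$. Let $\eta_B$ be its minimum on $B$. By \eqref{eq.sign}, and since $\sum_B\zeta=0$,
\[
\sum_B\eta^2\bigl(\delta^2-(\delta^-)^2\bigr)
\le\sum_B\bigl[2\delta_B(\eta^2-\eta_B^2)\zeta-\eta^2\zeta^2\bigr]
\le C\ell^{-2}\delta_B^2-\tfrac12\sum_B\eta^2\zeta^2 .
\]
By Proposition~\ref{prop.var}, $\E\delta(c)^2$ and $\E\delta_B^2$ are at most $C_H\ell^{1-\gamma}$ in the range considered. Summing over blocks proves \eqref{eq.cacc}.

For $c\in B(u,k)$, let $\xi^{(\ell)}(c)$ be the average duration of $c$ over the copies on the cubes $z+[-4\ell,4\ell]^d$ with $|z-u|\le\ell$, started at levels in $(k-\ell^2,k]$. By Jensen's inequality, $\E(\xi^{(\ell)}-\xi^{(2\ell)})^2$ is at most an average of $\E\zeta^2$ over at least $\ell^{2d+4}$ pairs of copies.

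Group these pairs by their relative position in space and level. There are at most $C\ell^{d+2}$ groups. By shift invariance and \eqref{eq.cacc}, the sum over each group is at most $C\ell^{d+1-\gamma}$. Hence
\[
\E(\xi^{(\ell)}-\xi^{(2\ell)})^2\le C\ell^{-1-\gamma}.
\]
Let $\xi^*$ be the limit in mean square along powers of two. This gives (a).

For (b), let $L$ be large and take a power of two $\ell\in(L/40,L/20]$. By (a) we may replace $\xi^*$ by $\xi^{(\ell)}$. At most $C_H\ell^{d+2}$ copies enter its definition in the given range, each with weight at most $\ell^{-d-2}$. Apply \eqref{eq.cacc} to each of them together with the given copy. Finally, (c) follows from (b) and Lemma~\ref{lem.mom}(c), on letting $L\to\infty$.
\end{proof}

By (c) and the ergodic theorem, almost surely every site has a $1$-full block for $\xi^*$. So any two cells are joined by a finite chain of steps, each either from $c$ to $c^\pm$ or between active cells of one block. We refer to this as \emph{connectivity}.

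\subsection{Absence of barriers}

We need a quantitative form of connectivity. The errors in Proposition~\ref{prop.limit}(a) have density $\ell^{-1-\gamma}$, whereas a barrier at scale $\ell$ needs density of order $\ell^{-1}$.

\begin{lemma}\label{lem.perc}
There are constants $a>0$ and $k_0$ such that the following holds. Call a site $u$ \emph{open} if one of the blocks $B(u,0),\dots,B(u,k_0-1)$ is $a$-full for $\xi^*$. In any coordinate plane, with probability at least $1-CN^{-\gamma/10}$, the rectangle $[0,2N]\times[0,N]$ has at least $N/2$ disjoint open crossings in the long direction.
\end{lemma}

\begin{proof}
Let
\[
Y_u=\frac1{k_0}\sum_{0\le k<k_0}\min\Bigl\{1,\min_{c\in B(u,k)}\xi^*(c)\Bigr\},
\]
and define $a$ by $\E Y_u=4a$. Then $a>0$, and $a$ does not depend on $k_0$. If $Y_u\ge a$ then $u$ is open. Define $Y_u^{(\ell)}$ in the same way from $\xi^{(\ell)}$. Uniformly in $k_0$,
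\[
\E(Y_u-Y_u^{(\ell)})^2\le C\ell^{-1-\gamma}.
\]

Choose powers of two $\ell_j$, with $\ell_0$ large and $\ell_j^{1+\gamma/10}\le\ell_{j+1}<2\ell_j^{1+\gamma/10}$. Call $u$ \emph{$j$-open} if $Y_u^{(\ell_j)}\ge a(1+2^{-j})$. Call it \emph{$j$-lost} if it is $j$-open but is not both open and $(j+1)$-open. By Chebyshev's inequality,
\[
\pr(u\text{ is $j$-lost})\le C4^j\ell_j^{-1-\gamma}.
\]

An \emph{$N$-path} is a self-avoiding path in the plane, with diagonal steps allowed, stopped on first reaching distance $N$ from its start. Put $\mu_j=\frac12+2^{-j-1}$. Call a square of side $\ell_j$ \emph{$j$-bad} if some $\ell_j$-path starting in it has fewer than $\mu_j\ell_j$ sites which are $j$-open. Let $\pi_j$ be the probability of this event. For two squares at distance more than $12\ell_j$, these events are independent.

Let $N\ge\ell_{j+1}$, take a square $\Lambda$ of side $N$, and tile its $N$-neighbourhood by squares of side $\ell_j$. Except with probability
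\begin{equation}\label{eq.step}
C(N/\ell_j)^4\pi_j^2+C8^jN\ell_j^{-1-\gamma},
\end{equation}
no two $j$-bad tiles are at distance more than $12\ell_j$, and at most $2^{-j-3}N$ sites of the neighbourhood are $j$-lost. Suppose that both statements hold.

An $N$-path from $\Lambda$ contains $\lfloor N/(\ell_j+1)\rfloor$ disjoint $\ell_j$-paths, beginning at its first visits to distances $0,\ \ell_j+1,\ 2(\ell_j+1),\dots$ from its start. The $j$-bad tiles lie in a set of diameter at most $14\ell_j$, so at most $15$ of these paths begin in one. Hence the number of sites on the $N$-path which are both open and $(j+1)$-open is at least
\[
\mu_jN-N/\ell_j-16\ell_j-2^{-j-3}N\ge\mu_{j+1}N ,
\]
provided that $\ell_0$ is large.

Take $N=\ell_{j+1}$. If $\pi_j\le\ell_j^{-\gamma/2}$, then \eqref{eq.step} gives
\[
\pi_{j+1}\le C\ell_j^{-0.6\gamma}+C8^j\ell_j^{-0.9\gamma}\le\ell_{j+1}^{-\gamma/2},
\]
again provided that $\ell_0$ is large. Fix such an $\ell_0$, which also satisfies $\E Y_u^{(\ell_0)}\ge3a$. None of these requirements involves $k_0$. By the ergodic theorem, $\pr(u\text{ is $0$-open})\to1$ as $k_0\to\infty$. So we may fix $k_0$ with $\pi_0\le\ell_0^{-\gamma/2}$, and then $\pi_j\le\ell_j^{-\gamma/2}$ for all $j$.

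Finally let $\ell_{j+1}\le N<\ell_{j+2}$, so that $N\le C\ell_j^{1+0.21\gamma}$. Then \eqref{eq.step} is at most $CN^{-\gamma/10}$. Apart from an event with probability of this order, every $N$-path starting on a long side of the rectangle contains at least $N/2$ open sites. Any set of sites which meets all long crossings contains a path, with diagonal steps allowed, joining the two long sides. Hence no set of fewer than $N/2$ open sites meets all the open crossings, and Menger's theorem completes the proof.
\end{proof}

For cells $c,c'$ of the same block, put
\[
\omega(c,c')=\min\{1,\xi^*(c),\xi^*(c')\}^2 .
\]
A random function $f$ on cells has \emph{stationary increments} if its differences $f(c)-f(c')$ are functions of $W$ which are invariant under the joint shifts. For such $f$ let
\[
\Gamma_B=\sum_{c\in B}|f(c^+)-f(c)|+\sum_{c,c'\in B}\omega(c,c')|f(c)-f(c')|,\qquad [f]=\E\Gamma_{B_0}.
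\]

\begin{lemma}\label{lem.poinc}
If $f$ has stationary increments, then for each cell $c$, each coordinate vector $e$ and each $\eps>0$,
\[
\limsup_{N\to\infty}\pr\bigl(|f(c+Ne)-f(c)|>\eps N\bigr)\le C[f]/\eps .
\]
\end{lemma}

\begin{proof}
Let $\hat f(u)=f((u,u+e),0)$. It suffices to consider $\hat f(Ne)-\hat f(0)$. Let $\Gamma(u)$ be the sum of the $\Gamma_{B(v,k)}$ over $-1\le k<k_0$ and over $v=u$ or $v\sim u$.

If $u$ is open, then on the cells $(\sigma,j)$ with $\sigma$ at $u$ and $0\le j\le2k_0$, the function $f$ varies by at most $C\Gamma(u)$. Neighbouring sites share a slot. So for open neighbours $u,v$,
\[
|\hat f(u)-\hat f(v)|\le C(\Gamma(u)+\Gamma(v)).
\]

Work in a coordinate plane whose first axis is $e$. Let $R_i$ be $[0,2^{i+1}]\times[0,2^i]$ for even $i$, and $[0,2^i]\times[0,2^{i+1}]$ for odd $i$. If $R_i$ has the crossings of Lemma~\ref{lem.perc}, then along one of them $\hat f$ varies by at most $C2^{-i}\sum_{u\in R_i}\Gamma(u)$. This bound has mean at most $C2^i[f]$.

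Long crossings of $R_i$ and $R_{i+1}$ must meet. If $I$ is even and $N\le2^I<4N$, then long crossings of $R_I$ and $Ne+R_{I-1}$ must also meet. Fix $i_0$. With probability at least $1-C2^{-i_0\gamma/10}$, all the rectangles $R_i$ and $Ne+R_i$ with $i_0\le i\le I$ have the required crossings.

In that case $|\hat f(Ne)-\hat f(0)|$ is at most the sum of the oscillations of $\hat f$ on $R_{i_0}$ and on $Ne+R_{i_0}$, plus a variable of mean at most $CN[f]$. The two oscillations are finite, and their laws do not depend on $N$. Apply Markov's inequality, let $N\to\infty$, and then let $i_0\to\infty$.
\end{proof}

\section{Correctors}\label{sec.corr}

Let $A_*$ be the operator which, in each block, replaces the values of a function on the cells active for $\xi^*$ by their average, and leaves the other values alone. Put $Q_*=I-A_*$.

For a stationary field $f$ write $\langle f\rangle=(4d)^{-1}\sum_{c\in B_0}\E f(c)$ and $\|f\|^2=\langle f^2\rangle$. On the resulting Hilbert space, $A_*$ and $Q_*$ are orthogonal projections. The map $f\mapsto f^-$ is unitary, with inverse $f\mapsto f^+$.

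Let $x(c)$ be the midpoint of the slot of $c$, and put $p(c)=x(c)-u$ for $c\in B(u,k)$. Call a bounded stationary field $\chi$ \emph{admissible} if $J=\chi-\chi^-$ can be written as
\[
J(c)=\sum_{c'\in B}\theta(c,c')\qquad(c\in B),
\]
where $\theta$ is stationary and antisymmetric, and $|\theta|$ is at most a constant multiple of $\omega$. Then $Q_*J=J$. The weight $\omega$ will allow us to pass from $\xi^*$ back to the finite system.

\begin{lemma}\label{lem.corr}
(a) For each coordinate $i$ and each $\eps>0$, there is an admissible $\chi$ with $\|Q_*(p_i+\chi)-J\|\le\eps$.

(b) Each square integrable stationary field $f$ with $\langle f\rangle=0$ is a limit in norm of fields $\psi^--A_*\psi$, with $\psi$ bounded and stationary.
\end{lemma}

\begin{proof}
(a) We show that the fields $J-Q_*\chi$, with $\chi$ admissible, are dense in the range of $Q_*$. Let $h=Q_*h$ be orthogonal to all of them, so that $\langle hJ\rangle=\langle h\chi\rangle$ for all admissible $\chi$. We must prove that $h=0$.

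Consider the space of pairs $(F,G)$, where $F$ is a stationary field and $G$ is a stationary antisymmetric function on pairs of cells in the same block. Give it the norm $\E\sum_{B_0}|F|+\E\sum_{B_0\times B_0}\omega|G|$. Its dual consists of the pairs $(\chi,\theta)$ with $\chi$ bounded and $|\theta|$ at most a multiple of $\omega$. These act by
\[
\E\sum_{B_0}\chi F+\tfrac12\,\E\sum_{B_0\times B_0}\theta G .
\]
Define the gradient of $f$ to be the pair $(f^+-f,\ f(c)-f(c'))$; its norm is $[f]$. A functional $(\chi,\theta)$ vanishes on the gradients of all bounded stationary fields exactly when $\chi-\chi^-=\sum_{c'}\theta(\cdot,c')$, that is, when it exhibits $\chi$ as admissible.

By assumption every such functional vanishes on $(-h,\ h(c)-h(c'))$. By the Hahn--Banach theorem, this pair is the limit of the gradients of bounded stationary fields $f_m$. Pass to an almost surely convergent subsequence. By connectivity, all the differences $f_m(c)-f_m(c')$ converge. They define a function $f$ with stationary increments such that $[f-f_m]\to0$ and
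\[
f^+=f-h=A_*f .
\]
Apply Lemma~\ref{lem.poinc} to $f-f_m$ and let $m\to\infty$. Moving along one axis at a time, we find that for all cells $c,c'$ and each constant $H$,
\begin{equation}\label{eq.sublin}
\ell^{-1}\bigl(f(c+z)-f(c'+z')\bigr)\to0\quad\text{in probability as }\ell\to\infty,
\end{equation}
uniformly over $z,z'\in\Z^d$ with $|z|,|z'|\le H\ell$.

Let $\eta$ be a smooth compactly supported function on $\R^d$ with integral $1$. With $\mathrm i=\sqrt{-1}$, put
\[
U_k=\ell^{-d}\sum_\sigma\eta(x(\sigma)/\ell)\,e^{\mathrm if(\sigma,2k+1)/\ell}.
\]
The modulus of $U_k$ depends only on the increments of $f$. So $\E|U_1|^2=\E|U_0|^2$, and therefore
\begin{equation}\label{eq.neg}
\operatorname{Re}\E\bigl[\overline{U_0}(U_1-U_0)\bigr]\le0 .
\end{equation}
Let $f_u$ be the average of $f$ over the active cells of $B(u,0)$. On these cells $f^+=f_u$ and $f=f_u+h$, and on the others $h=0$. Hence
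\[
U_1-U_0=\ell^{-d}\sum_ue^{\mathrm if_u/\ell}\sum_{c\in B(u,0)}\eta(x(c)/\ell)\bigl(1-e^{\mathrm ih(c)/\ell}\bigr).
\]
Expand the exponential to second order and $\eta$ to first order, and use $\sum_Bh=0$. The remainder in the exponential is at most $C\ell^{-2}\min\{h^2,|h|^3/\ell\}$. Since $\|h\|<\infty$, we obtain
\[
\ell^2(U_1-U_0)=\ell^{-d}\sum_ue^{\mathrm if_u/\ell}\sum_{c\in B(u,0)}\Bigl[\tfrac12\eta(u/\ell)h(c)^2-\mathrm i\,h(c)\,p(c)\cdot\nabla\eta(u/\ell)\Bigr]
\]
up to an error which tends to $0$ in mean.

The variables $\overline{U_0}e^{\mathrm if_u/\ell}$ are bounded. By \eqref{eq.sublin} they tend to $2d$ in probability, uniformly over the $u$ which contribute. Since $\int\eta=1$ and $\int\nabla\eta=0$, it follows that
\[
\ell^2\,\E\bigl[\overline{U_0}(U_1-U_0)\bigr]\to d\,\E\sum_{B_0}h^2 .
\]
Comparing with \eqref{eq.neg}, we see that $h=0$.

(b) If $h$ is orthogonal to all the fields $\psi^--A_*\psi$, then $h^+=A_*h$. So $\|A_*h\|=\|h\|$, which gives $A_*h=h$ and then $h^+=h$. By connectivity $h$ takes the same value on all cells, and by ergodicity this value is not random.
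\end{proof}

We can now identify the diffusion constant.

\begin{lemma}\label{lem.kappa}
There is a constant $\kappa\in(0,\infty)$ such that, whenever $\chi$ is as in Lemma~\ref{lem.corr}(a) for the coordinate $i$,
\[
\bigl|\langle Jp_j\rangle-\tfrac12\kappa\,\mathbf 1_{i=j}\bigr|\le C\eps\qquad(1\le j\le d).
\]
\end{lemma}

\begin{proof}
For admissible $\chi$ we have $\|\chi-J\|=\|\chi\|$, and so $2\langle\chi J\rangle=\|J\|^2$. Let $v\in\R^d$ and $\rho=Q_*(v\cdot p+\chi)-J$. Since $Q_*J=J$, it follows that
\begin{equation}\label{eq.J}
\|J\|^2=2\langle(v\cdot p-\rho)J\rangle .
\end{equation}
When $v=0$ this gives $\|J\|\le2\|\rho\|$. Apply this to the difference of two choices of $\chi$. We see that, as $\eps\to0$, the fields $J$ converge to a limit $J^i$ which does not depend on the choices, and that $\|J-J^i\|\le2\eps$.

By this uniqueness, the vector $(J^1,\dots,J^d)$ transforms like $p$ under reflections and permutations of the coordinates. So $2\langle J^ip_j\rangle=\kappa\mathbf 1_{i=j}$ for some $\kappa$, and \eqref{eq.J} shows that $\kappa=\|J^i\|^2$.

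It remains to show that $\kappa>0$. The function $f=x_i+\chi$ has stationary increments, and it increases by $N+O(1)$ over $N$ steps in direction $i$. So Lemma~\ref{lem.poinc} gives $[f]\ge1/C$. On the other hand $f-f^-=J$ and $Q_*f=J+\rho$, so $[f]\le C(\|J\|+\eps)$. Now let $\eps\to0$.
\end{proof}

\section{Gaussian fluctuations}\label{sec.main}

We return to the process on the torus. Let $A$ be the averaging operator defined by its own active cells, and let $Q=I-A$. Fix $\tau>0$ and a smooth function $\varphi$, and put
\[
\Phi(\cdot,s)=e^{(\tau-s)\kappa\Delta}\varphi,\qquad t=\tau L^2,\qquad N=\lfloor t-L^{3/2}\rfloor .
\]
We evaluate a function of $(x,s)$ at the cell $c=(\sigma,j)$ by taking $(x,s)=(x(\sigma)/L,\ j/(2L^2))$. First we construct an approximate solution of the equation $q^-=Aq$.

\begin{lemma}\label{lem.approx}
For each $\eps\in(0,1)$ there is a random function $\tilde q$ on the cells with $0\le j\le2N$, such that $|\tilde q-\Phi|\le C_\eps/L$ everywhere and $r=\tilde q^--A\tilde q$ satisfies
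\[
\limsup_{L\to\infty}\ n^{-1}\,\E\sum_c\bigl(|Ar(c)|+r(c)^2\bigr)\le C\eps .
\]
Here the sum is over the cells of levels $0,\dots,N-1$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem.corr}(a) to choose vectors of fields $\chi$ and $J$, with one component for each coordinate. By Lemmas~\ref{lem.corr}(b) and~\ref{lem.kappa}, there is a bounded stationary matrix field $\psi$ with
\begin{equation}\label{eq.second}
\|J\otimes p-\tfrac12\kappa I-\psi^-+A_*\psi\|\le C\eps .
\end{equation}

Using a fixed smooth partition of unity, write $\Phi=\sum_\alpha\Phi_\alpha$, where each $\Phi_\alpha$ is supported in a spatial cube of radius $1/5$. For each $\alpha$, cut the torus open into a cube with the same centre, and extend $W$ to $\Z^d\times\Z$ by independent variables. Our process is then a copy, and $\xi^*,\chi,J,\psi$ are defined for this $\alpha$. Let $\tilde q=\sum_\alpha\tilde q_\alpha$, where
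\[
\tilde q_\alpha=\Phi_\alpha+L^{-1}\chi\cdot\nabla\Phi_\alpha+L^{-2}\psi:\nabla^2\Phi_\alpha
\]
and the colon denotes the entrywise inner product of matrices.

On the block $B(u,k)$, expand about the point $(u/L,k/L^2)$. Since $\tilde q^--A\tilde q=\tilde q^--\tilde q+Q\tilde q$ and $\chi^--\chi=-J$, the contribution of $\alpha$ to $r$ is
\begin{align}\label{eq.res}
&L^{-1}\bigl(Q(p+\chi)-J\bigr)\cdot\nabla\Phi_\alpha
-L^{-2}\bigl(J\otimes p-\tfrac12\kappa I-\psi^-+A\psi\bigr):\nabla^2\Phi_\alpha\notag\\
&\qquad-\tfrac12L^{-2}(\partial_s+\kappa\Delta)\Phi_\alpha+Q\bigl(O(L^{-2})\bigr)+O(L^{-3}).
\end{align}
The implied constants may depend on $\eps$. The terms containing $\partial_s+\kappa\Delta$ cancel when we sum over $\alpha$.

Next we compare $A$ with $A_*$. Put $\zeta=\xi-\xi^*$. By Proposition~\ref{prop.limit}(b), the average of $\E\zeta^2$ over the relevant cells is $O(L^{-1-\gamma})$. Each queue jumps at rate at most $2$, so $\pr(0<\xi(c)\le\lambda)\le2\lambda$. Hence the probability that $c$ is active for just one of $\xi$ and $\xi^*$ is at most
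\[
2\lambda+\pr(0<\xi^*(c)\le\lambda)+\lambda^{-2}\E\zeta(c)^2 .
\]
Letting $L\to\infty$ and then $\lambda\to0$, we see that $A=A_*$ on all but an expected proportion $o(1)$ of the relevant blocks. All our fields are bounded. So the average of $\E r^2$ is at most $(C\eps^2+o(1))L^{-2}$. Also, by \eqref{eq.second}, the second term of \eqref{eq.res} has average absolute value at most $(C\eps+o(1))L^{-2}$.

To bound $Ar$, note that $AQ=0$ and that $A$ does not increase the $\ell^1$ norm on a block. The only term still to be considered is $L^{-1}AJ\cdot\nabla\Phi_\alpha$. Write each component of $J$ as $\sum_{c'}\theta(\cdot,c')$. The pairs $c,c'$ which are both active for $\xi$ contribute nothing to $AJ$, by antisymmetry. In any other pair, one of the two cells has $\zeta=-\xi^*$, and so
\[
|\theta(c,c')|\le C_\eps\,\omega(c,c')\le C_\eps\bigl(\zeta(c)^2+\zeta(c')^2\bigr).
\]
Thus $L^{-1}\E|AJ|$ is $O(L^{-2-\gamma})$ on average. The lemma follows, since there are $O(nL^2)$ cells.
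\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $q_s$ be as in Lemma~\ref{lem.extra}, with $\phi(u)=\varphi(u/L)$. For $c=(\sigma,j)$, put $q(c)=q_s(\sigma_s)$ with $s=\min\{S(c),t\}$. The site $\sigma_s$ and the value $q_s(\sigma_s)$ can change only when the queue to which $\sigma$ points jumps. Therefore
\[
q_s(\sigma_s)=q(c^-)\qquad\text{for }S(c^-)\le s<S(c),\ s\le t .
\]
The slots pointing to $u$ just before time $T_B$ are those of the active cells of $B=B(u,k)$. So the definition of the walker gives
\begin{equation}\label{eq.back}
q^-=Aq\ \text{ on blocks with }T_B\le t,\qquad q^-=q\ \text{ on other blocks.}
\end{equation}

Let $\mathcal G$ be the event that $|y_k(\sigma)|\le\frac12L^{3/2}$ for all $\sigma$ and all $k\le N$. By Lemma~\ref{lem.conc}, $\pr(\mathcal G)\to1$. On $\mathcal G$ we have $t-2L^{3/2}\le S(\sigma,2N)\le t$ for all $\sigma$, and every block below level $N$ has $T_B\le t$.

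First we estimate $q$ at level $N$. Put $R=q-\varphi$. On a block with $T_B\le t$ we have $R^-=AR-Q\varphi$. The two terms are orthogonal, so
\[
\sum_B(R^-)^2\le\sum_BR^2+CL^{-2}.
\]
On other blocks $R^-=R$, and $|R(\sigma,j)|\le C/L$ for large $j$. On $\mathcal G$, the number of blocks at level $N$ or above with $T_B\le t$ is $\sum_uX_t(u)-nN$. Since $\sum_uX_t(u)$ is Poisson with mean $nt$, summing over these levels gives
\begin{equation}\label{eq.term}
n^{-1}\,\E\Bigl[\mathbf 1_{\mathcal G}\sum_\sigma(q-\varphi)^2(\sigma,2N)\Bigr]\le CL^{-1/2}.
\end{equation}

Now put $R=\tilde q-q$ instead, with $\tilde q$ from Lemma~\ref{lem.approx}. For large $L$ we have $|R|\le C$. On $\mathcal G$ we have $R^-=AR+r$ below level $N$, and so
\[
\sum_B(R^-)^2+\sum_B(QR)^2=\sum_BR^2+2\sum_BR\,Ar+\sum_Br^2 .
\]
Sum over the levels $k,\dots,N-1$. Both $\sum_\sigma R(\sigma,2k)^2$ and the sum of $(QR)^2$ over these levels are at most
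\[
\mathcal E=\sum_\sigma R(\sigma,2N)^2+C\sum_c\bigl(|Ar|+r^2\bigr).
\]
Since $R^--R=r-QR$, we have $\sum_\sigma R(\sigma,j)^2\le C\mathcal E$ for odd $j<2N$ as well. By \eqref{eq.term} and Lemma~\ref{lem.approx}, $\limsup n^{-1}\E[\mathbf 1_{\mathcal G}\mathcal E]\le C\eps$. As $\eps$ is arbitrary,
\begin{equation}\label{eq.hom}
\max_{0\le j\le2N}\ n^{-1}\,\E\Bigl[\mathbf 1_{\mathcal G}\sum_\sigma(q-\Phi)^2(\sigma,j)\Bigr]\to0 .
\end{equation}

Apply Lemma~\ref{lem.extra} with $G_s(u)=\Phi(u/L,s/L^2)$. The integrand on its right side is bounded. So the complement of $\mathcal G$, and the times after $S(\sigma,2N)$, contribute $o(nL^2)$. On $\mathcal G$, if $c$ is below level $N$ and $S(c^-)\le s<S(c)$, then $G_s(\sigma_s)=\Phi(c^-)+O(L^{-1/2})$. Hence the right side is at most
\[
C\,\E\Bigl[\mathbf 1_{\mathcal G}\sum_c\xi(c)\,(q-\Phi)^2(c^-)\Bigr]+o(nL^2),
\]
with the sum over the cells below level $N$. Since $\xi(c)\le W_B$ and $q-\Phi$ is bounded, the Cauchy--Schwarz inequality and \eqref{eq.hom} show that this is $o(nL^2)$. We have proved that
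\[
Z^L_\tau(\varphi)-L^{-1-d/2}\sum_u\int_0^{\tau L^2}\Phi(u/L,s/L^2)\,dM_s(u)\ \to\ 0\quad\text{in mean square.}
\]

Thus any linear combination of the $Z^L_{\tau_i}(\varphi_i)$ is approximated in mean square by such a stochastic integral. Its integrand $F(x,s)$ is the corresponding combination of the functions $\mathbf 1_{s\le\tau_i}\,e^{(\tau_i-s)\kappa\Delta}\varphi_i$. The integral is a martingale with jumps of size $O(L^{-1-d/2})$. Its predictable quadratic variation at time $\tau L^2$ is
\[
\frac1{2d\,nL^2}\int_0^{\tau L^2}\sum_\sigma F(\sigma_s/L,s/L^2)^2\,ds .
\]
Since $\sigma_s$ is always an end of $\sigma$, this converges to $\int_0^\tau\!\int F^2\,dx\,ds$, uniformly over sample paths. A sequence of martingales whose jumps tend uniformly to zero, and whose predictable quadratic variations converge to a continuous deterministic function, converges to the Gaussian martingale with that variance \cite[Theorem 7.1.4]{EK}. This gives the stated limit, and the variances converge as well.
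\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.gff}]
For trigonometric polynomials $\varphi,\psi$ of mean zero,
\[
\int_0^\tau\bigl(e^{s\kappa\Delta}\varphi,e^{s\kappa\Delta}\psi\bigr)\,ds\to(2\kappa)^{-1}\bigl(\varphi,(-\Delta)^{-1}\psi\bigr)\qquad\text{as }\tau\to\infty .
\]
The non-constant Fourier modes of $Z^L_\tau$ form a random element of a countable product of lines, on which convergence in distribution is metrisable. The result now follows from Theorem~\ref{thm.main} by a diagonal argument.
\end{proof}

\end{document}
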